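\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\one}{\mathbf 1}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm d}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sgn}{sgn}

\title[Entangled Hardy spaces]{On Hardy spaces for entangled dilations and symmetric spaces of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
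\subjclass[2020]{42B30, 42B25, 43A80, 43A85}
\keywords{Hardy spaces, Zygmund dilations, multi-parameter analysis, area integral, symmetric spaces}

\begin{document}
\allowdisplaybreaks

\begin{abstract}
We decide whether the maximal function and the square function define the same Hardy space $H^1$ under the Zygmund dilations $(x_1,x_2,x_3)\mapsto(sx_1,tx_2,stx_3)$. On $\R^3$ they do not: neither norm controls the other, and an explicit Fefferman--Pipher multiplier fails to map the maximal space into $L^1$. On the Heisenberg group they do, and the same holds on every nilpotent group with $k$-parameter dilations in which the entanglement comes from Lie brackets. Our class of kernels contains the Poisson kernels of all Riemannian symmetric spaces of non-compact type. We thus obtain, in arbitrary rank, the $L^1$ equivalence of the admissible maximal function and the area integral, due to Fefferman--Stein in the half-space and to Gundy--Stein in the bi-disc.
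\end{abstract}

\maketitle

\section{Introduction}
This paper starts from the work of Li--Martikainen \cite{LM} and Hyt\"onen--Li--Martikainen--Vuorinen \cite{HLMV} on the Zygmund dilations $(x_1,x_2,x_3)\mapsto(sx_1,tx_2,stx_3)$. These dilations are entangled: three coordinates are governed by two parameters. The question behind that work is how much of the two-parameter product theory survives the entanglement. On $L^p$, $p>1$, there are answers for singular integrals \cite{RS}, weights \cite{FP,HLMV} and commutators \cite{LM}. The endpoint behaviour of the positive maximal operator was found by C\'ordoba \cite{Co} and, in more parameters, by Martikainen \cite{Ma}. Here we study the basic theorem of the theory at $p=1$.

That theorem says that the smooth maximal function is integrable if and only if the square function is. It is due to Fefferman--Stein \cite{FS} in one parameter, and to Folland--Stein \cite{FoS} on homogeneous groups. The product version was proved by Gundy--Stein \cite{GS}, following Malliavin--Malliavin \cite{MM}, and was simplified and extended by Merryfield \cite{Me}. More recent versions cover products of stratified groups \cite{CFLY} and flag structures \cite{CCLLO}. For Zygmund dilations a Hardy space has been defined by means of a square function \cite{HLLTW}, but we know of no comparison with the maximal function.

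The question also has an older form. The Zygmund dilations are automorphisms of the Heisenberg group, which is the boundary of $SL(3,\R)/SO(3)$ in the same way as $\R$ is the boundary of the half-plane. In general, a symmetric space of non-compact type and rank $k$ can be written as $N\times\R^k$, where $N$ is a nilpotent group carrying $k$-parameter dilations $\delta_v$. These are entangled unless the space is a product of spaces of rank one. Let $B_v$ be the dilates of the unit ball of $N$. The admissible maximal function and the area integral of a function $u$ on $N\times\R^k$ are
\begin{equation}\label{eq:uS}
\begin{split}
u^*(x)&:=\sup_{v\in\R^k}\sup_{y\in xB_v}|u(y,v)|,\\
Su(x)&:=\Big(\int_{\R^k}\frac1{|B_v|}\int_{xB_v}|\partial_{v_1}\cdots\partial_{v_k}u(y,v)|^2\ud y\ud v\Big)^{1/2}.
\end{split}
\end{equation}
Area theorems in rank one, and for products of such spaces, are due to Kor\'anyi--Putz \cite{KP1,KP2}. To our knowledge the $L^1$ comparison of $u^*$ and $Su$ has not been known in any irreducible space of higher rank. The closest results concern $p>1$: Sj\"ogren's maximal theorem for Poisson integrals \cite{Sj}, and the Littlewood--Paley theory of Steger--Trojan \cite{ST} on triangle buildings.

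The two forms of the question turn out to have opposite answers. Our main result is that on \textbf{every} symmetric space of non-compact type
$$
\|u^*\|_{L^1(N)}\sim\|Su\|_{L^1(N)}
$$
for the Poisson integral $u$ of any $f\in L^1(N)$ (Theorem \ref{thm:sym}). This is a case of a real-variable theorem, which holds on all $k$-stratified groups and shows that the resulting space $H^1$ does not depend on the kernel (Theorem \ref{thm:main}). On $\R^3$ with the Zygmund dilations, however, \textbf{both} inequalities fail (Theorem \ref{thm:euclid}). Moreover, the multiplier $\xi_3(\xi_1^2\xi_2^2+\xi_3^2)^{-1/2}$ of \cite{LM} does not map the maximal Hardy space into $L^1$. The difference is that on the Heisenberg group the entangled direction is a commutator of the other two. We consider only $p=1$, and do not treat $p<1$ or local area theorems.

A few words on the proofs. We express cancellation by words in the generating vector fields. The order of the letters in a word tells us in which order to treat the parameters. Each parameter is then moved from $f$ to a cut-off function by a heat flow on a normal subgroup. The model for this step is Merryfield's inequality \cite{Me}, but our flows do not commute, and each of them depends on the remaining parameters.

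For the converse, the usual almost diagonal estimates are unavailable. Already on the Heisenberg group, the convolution of cancellative bumps at the scales $0$ and $(l,-l)$ need not be small in $L^1$. We therefore telescope through coarser scales only, and control the truncated sums in $L^2$ by a quantitative Mautner phenomenon. Here we use the smoothing of iterated convolutions, an idea of Christ \cite{Ch} and Ricci--Stein \cite{RS2}. Finally, the slowly decaying tails of the Poisson kernel are handled by a logarithmic bound for shifts, in the spirit of \cite{Sj}.

\subsection*{Notation}
We write $[k]=\{1,\dots,k\}$ and $\one=e_1+\dots+e_k$, and order $\R^k$ coordinatewise. The constants $c,C>0$, and those implicit in $\lesssim$ and $\sim$, may change from line to line and never depend on $f$. We denote by $\cD$ and $\cS$ the test functions and the Schwartz functions on $N$. By $\|\cdot\|_{\cS}$ we mean a Schwartz norm whose order may change between occurrences. Functions are real-valued, except in Section \ref{sec:euclid}. We often use that an estimate
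\begin{equation}\label{eq:dist}
|\{G>t\}|\le C_0\Big(|\{F>t\}|+t^{-2}\int_{\{F\le t\}}F^2\Big),\qquad t>0,
\end{equation}
for non-negative $F,G$ integrates to $\|G\|_1\le2C_0\|F\|_1$.

\section{Multi-stratified groups and their kernels}
\subsection{Groups and dilations}
\begin{defn}
A simply connected Lie group $N$ is \emph{$k$-stratified} if its Lie algebra has a grading
$$
\fn=\bigoplus_{\gamma\in\N^k\setminus\{0\}}\fn_\gamma,\qquad[\fn_\gamma,\fn_{\gamma'}]\subset\fn_{\gamma+\gamma'},
$$
such that the spaces $V_i:=\fn_{e_i}$ are non-zero and together generate $\fn$. For $v\in\R^k$, the dilation $\delta_v$ is the automorphism that multiplies $\fn_\gamma$ by $2^{-\gamma\cdot v}$.
\end{defn}
The Heisenberg group with the Zygmund dilations is $2$-stratified, while $\R^3$ with the same dilations is not.

The number $d:=\dim N$ bounds the total degrees that occur. Fix a homogeneous basis $Y_1,\dots,Y_d$, ordered by total degree, and declare it orthonormal. Put $|x|:=|\log x|$, $B:=\{|x|\le1\}$ and $B_v:=\delta_vB$. The group law is polynomial, and
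\begin{equation}\label{eq:coord}
(t_1,\dots,t_d)\mapsto\exp(t_1Y_1)\cdots\exp(t_dY_d)
\end{equation}
is a measure preserving polynomial bijection with a polynomial inverse. Hence
$$
Mf(x):=\sup_{v\in\R^k}\frac1{|B_v|}\int_{xB_v}|f|
$$
is dominated by a composition of $d$ one-dimensional maximal operators. By the Fefferman--Stein inequality, $M$ is bounded on $L^p(\ell^q)$ for $1<p<\infty$ and $1<q\le\infty$.

We call a pair $(z,v)$ \emph{good} for a set $\Omega$ if $|zB_v\cap\Omega|\le|B_v|/2$. For every compact $Q\subset N$ there is $c_Q>0$ such that
\begin{equation}\label{eq:good}
M1_\Omega(x)\le c_Q\quad\Longrightarrow\quad(z,v)\text{ is good for all }v\text{ and all }z\in x\,\delta_vQ.
\end{equation}
If $G_n$, $n\in\Z^k$, are continuous and $G_n^*(x):=\sup_{xB_n}|G_n|$, then Fubini's theorem gives
\begin{equation}\label{eq:tent}
\sum_n\int_{\{z\colon(z,n)\text{ good}\}}|G_n|^2\le2\int_{\Omega^c}\sum_n(G_n^*)^2.
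\end{equation}

For $I\subset[k]$, let $N^I$ be the subgroup generated by $\exp V_i$, $i\in I$. Let $N_i$ be the normal subgroup with Lie algebra $\fh_i:=\bigoplus_{\gamma_i\ge1}\fn_\gamma$, and put $N_i':=N^{[k]\setminus\{i\}}$. Then $N=N_i\rtimes N_i'$. The group $N_i$ is stratified by the degree $\gamma_i$. Indeed, its first layer $\bigoplus_{\gamma_i=1}\fn_\gamma$ is spanned by $\Ad(N_i')V_i$, and the subalgebra generated by this layer is an ideal containing $V_i$.

\subsection{Words and cancellation}
For a measure or distribution $\kappa$ we write
$$
\pi(\kappa)f(x):=\int f(xy)\ud\kappa(y),\qquad\text{so that}\qquad\pi(\kappa*\kappa')=\pi(\kappa)\pi(\kappa').
$$
The image of $\kappa$ under $\delta_v$ is denoted by $\kappa_v$. We identify functions with densities, $y\in N$ with its point mass, and $X\in\fn$ with the distribution for which $\pi(X)f(x)=\frac{\mathrm d}{\mathrm dt}f(x\exp tX)|_{t=0}$.

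Fix bases of the spaces $V_i$. The basis vectors of $V_i$ are the \emph{letters of type $i$}, and a \emph{word} is a convolution product of letters, possibly empty. A word \emph{contains} $I\subset[k]$ if it has a letter of each type in $I$, and it is \emph{full} if it contains $[k]$. If $w$ has $\gamma_i$ letters of type $i$ for each $i$, then $w_v=2^{-\gamma\cdot v}w$. Every element of $\fn_\gamma$ is a linear combination of such words. This is how the generation hypothesis enters.

A measure is \emph{cancellative} if its image in $N/N_i$ vanishes for every $i$. This property is preserved by dilations and by convolution on either side. It holds for $\Phi*w$ and $w*\Phi$ if $\Phi\in\cS$ and $w$ is full. It also holds for $\Delta\psi$ and $\partial_1\cdots\partial_k\psi$, where
$$
\Delta\psi:=\sum_{I\subset[k]}(-1)^{|I|}\psi_{-\sum_{i\in I}e_i},\qquad\partial_i\psi:=\frac{\mathrm d}{\mathrm dr}\psi_{re_i}\Big|_{r=0}.
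$$
If $\psi$ is bounded, $f\in L^1$ and $\lambda\in\Z^k$, then
\begin{equation}\label{eq:tele}
\pi(\psi_\lambda)f=\sum_{n\le\lambda}\pi((\Delta\psi)_n)f,
\end{equation}
with absolute and uniform convergence, since $\|\psi_n\|_\infty\lesssim|B_n|^{-1}$.

We need two standard facts. First, if $\Phi\in\cS$ has zero image in $N/N_i$, then
\begin{equation}\label{eq:div}
\Phi=\sum_{Y_j\in\fh_i}\Phi^j*Y_j=\sum_{Y_j\in\fh_i}Y_j*\widetilde\Phi^j.
\end{equation}
Here $\Phi^j,\widetilde\Phi^j\in\cS$ depend linearly and continuously on $\Phi$, and belong to $\cD$ if $\Phi$ does. To see this, write $\Phi$ as a sum of Euclidean derivatives in the $N_i$ variables, and convert these to invariant ones; cf.\ \cite[Ch.~1]{FoS}. Likewise, a Schwartz function with integral zero is a sum of invariant derivatives. Second, by the theorem of Dixmier--Malliavin \cite{DM}, every element of $\cD$ is a finite sum of convolutions of two elements of $\cD$.

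\begin{lem}\label{lem:fact}
\textup{(a)} If $\sigma\in\cD$, then $\Delta\sigma$ is a finite sum of kernels $K*\Phi*w$ with $K,\Phi\in\cD$ and $w$ full.

\textup{(b)} There is $\phi\in\cD$ with $\int\phi=1$ such that $\Delta\phi$ is a finite sum of kernels $K*\Theta$, where $K,\Theta\in\cD$ are both cancellative.
\end{lem}
\begin{proof}
Put $T_i\Psi:=\Psi_{e_i}$, so that $\Delta=\prod_iT_i^{-1}(T_i-1)$. The operators $T_i^{\pm1}$ commute and preserve the kernels $w*\Phi*w'$, $\Phi\in\cD$, for given words $w,w'$. If $w$ and $w'$ have together $j$ letters of type $i$, then
$$
(T_i-2^{-j})(w*\Phi*w')=2^{-j}\,w*(T_i\Phi-\Phi)*w'.
$$
By \eqref{eq:div}, this is a sum of kernels of the same form, in which at most $d$ letters, one of them of type $i$, have been added to $w$. Alternatively, we may add them to $w'$.

For (a), start from empty words and apply the operators $T_i-1$ in turn, adding letters to $w'$ whenever it has none of type $i$. Then factor $\Phi$.

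For (b), add letters once on each side for each $i$. The numbers $j$ never exceed $2kd$, and the two steps with the same $i$ use different values of $j$. Therefore $\prod_i\prod_{j=0}^{2kd}(T_i-2^{-j})\sigma$ is a sum of kernels $w*\Phi*w'$ with both words full. It equals $\Delta\phi$ for $\phi:=\prod_iT_i\prod_{j=1}^{2kd}(T_i-2^{-j})\sigma$, and $\int\phi=1$ for a suitable $\sigma\in\cD$. Finally, factor $\Phi$.
\end{proof}

\begin{lem}\label{lem:LP}
Let $w$ be a non-empty word and $I$ the set of its types. For $1<p<\infty$ and $\Phi\in\cS$,
$$
\Big\|\Big(\sum_{n\in\Z^I}\ \sup_{v\in\R^k\colon\lfloor v_I\rfloor=n}|\pi((\Phi*w)_v)g|^2\Big)^{1/2}\Big\|_p\lesssim\|\Phi\|_{\cS}\|g\|_p.
$$
\end{lem}
\begin{proof}
On $\R$ the Dirac mass equals $a+b^{(4)}$, where $b$ is a smooth cut-off of $t_+^3/6$ and $a\in C_c^\infty$. Differentiating, we see that every $X\in\fn\setminus\{0\}$ can be written as
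\begin{equation}\label{eq:line}
X=\rho+X^4*\widetilde\rho,
\end{equation}
where $\rho,\widetilde\rho$ are $C_c^1$ densities of integral zero on the line $\exp\R X$.

We use up the types in $I$ one at a time. In the current word, take the rightmost letter of an unused type $i$ and commute it to the right end. This gives a sum of terms $w'*X$. Here $w'$ contains the other unused types, and $X\in\fn_\gamma$, where $\gamma-e_i$ involves only used types. Substitute \eqref{eq:line}, declare $i$ used, and continue with the word to the left of the density. In the end $w$ is a finite sum of terms $w'*\rho^{|I|}*\cdots*\rho^1$. In each term $\rho^j$ lives on a line of some degree $\gamma^j$, and $n\mapsto(\gamma^j\cdot n)_j$ is a triangular bijection of $\Z^I$.

Schwartz kernels are dominated by $M$. Hence the supremum in the lemma is bounded by a finite sum of terms $C\|\Phi\|_{\cS}M(\pi(\rho^{|I|}_n)\cdots\pi(\rho^1_n)g)$. Apply the $L^p(\ell^2)$ bound for $M$, and then $|I|$ times the Hilbert space valued Littlewood--Paley inequality on the line.
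\end{proof}

\section{Change of kernel}\label{sec:change}
From now on we fix $f\in L^1(N)$. For smooth $\Psi$ and $\eps\ge0$ put
$$
|||\Psi|||_\eps:=\int(1+|x|)^\eps\Big(|\Psi|+\sum_j|Y_j*\Psi|\Big)\ud x.
$$
\begin{defn}
A smooth function $\Psi$ is \emph{admissible} if there is $\eps>0$ such that $|||w*\partial^a\Psi|||_\eps<\infty$ for all words $w$ and all $a\in\N^k$.
\end{defn}
Schwartz functions are admissible. Admissible kernels and their derivatives $w*\partial^a\Psi$ are bounded, by Sobolev's inequality on the sets $Bx$.

For $n\in\Z^k$ put
$$
\Psi_n^\sharp f(x):=\sup_{y\in B,\ r\in[0,1]^k}|\pi((y*\Psi)_{n+r})f(x)|.
$$
This dominates $|\pi(\Psi_v)f|$ on $xB_v$ for $v\in n+[0,1]^k$. Sobolev's inequality in $(y,r)$ gives
\begin{equation}\label{eq:sob}
\Psi_n^\sharp f(x)\lesssim\sum_{w,a}\int_B\int_{[0,1]^k}\big|\pi\big((\partial^a(y*w*\Psi))_{n+r}\big)f(x)\big|\ud r\ud y,
\end{equation}
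with a finite sum. The same holds with any larger ball in place of $B$ on both sides. For $q\in\{2,\infty\}$ we define
$$
[\Psi]_q:=\big\|(2^{-\eta|n|}\pi(\Psi_n)f)_{n}\big\|_{L^1(\ell^q(\Z^k))},\qquad[\Psi]_q^\sharp:=\big\|(2^{-\eta|n|}\Psi_n^\sharp f)_{n}\big\|_{L^1(\ell^q(\Z^k))}.
$$
The parameter $\eta\ge0$ only serves to make these quantities finite. The estimates of this section are uniform in small $\eta$, and in later sections $\eta=0$.

\subsection{Shifts}
\begin{lem}\label{lem:shift}
For continuous $G_n$, $y\in N$ and $q\in\{2,\infty\}$,
$$
\big\|(G_n(\,\cdot\;\delta_ny))_n\big\|_{L^1(\ell^q)}\lesssim\log^d(2+|y|)\,\|(G_n^*)_n\|_{L^1(\ell^q)}.
$$
\end{lem}
\begin{proof}
For an open set $O$ of finite measure, let $O^y$ consist of those $x$ for which $x\,\delta_n(yB)\subset O$ for some $n\in\Z^k$. We first show that
\begin{equation}\label{eq:shiftset}
|O^y|\lesssim\log^d(2+|y|)\,|O|.
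\end{equation}
Let $(t_j)$ be the coordinates \eqref{eq:coord} of $y$. There is $\theta\ge(2+|y|)^{-C}$ such that $yB$ contains all points with coordinates $t_j+r_j$, $|r_j|\le\theta$. Define open sets by $O_d:=O$ and
$$
O_{j-1}:=\bigcup_{l\in\Z}\{x\colon x\exp(2^{-l}(t_j+r)Y_j)\in O_j\text{ for all }|r|\le\theta\}.
$$
Then $O^y\subset O_0$. On a coset of $\exp\R Y_j$, a component interval $U$ of $O_j$ contributes at most the intervals $U-2^{-l}t_j$ with $2^{-l}\theta\le|U|$. Those with $2^{-l}|t_j|\le|U|$ lie in $3U$, and there are $\lesssim\log(2+|t_j|/\theta)$ others. Thus $|O_{j-1}|\lesssim\log(2+|y|)|O_j|$, and \eqref{eq:shiftset} follows.

Let $F:=\|(G_n^*)\|_{\ell^q}$ and $\Omega:=\{F>t\}$. If $q=\infty$ and $|G_n(x\delta_ny)|>t$, then $x\in\Omega^y$, and we are done. If $q=2$, let $O:=\{M1_\Omega>c_B\}$, so that $|O|\lesssim|\Omega|$. For $x\notin O^y$, all pairs $(x\delta_ny,n)$ are good by \eqref{eq:good}. Now \eqref{eq:tent} and Chebyshev's inequality give \eqref{eq:dist} with $C_0\lesssim\log^d(2+|y|)$.
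\end{proof}
By Minkowski's inequality, for a measure $\kappa$, $\mu\in\Z^k$ and $\Theta\in\cD$ we get
\begin{equation}\label{eq:mink}
[\kappa*\Theta_\mu]_q\lesssim2^{\eta|\mu|}[\Theta]_q^\sharp\int\big(|\mu|+\log(2+|y|)\big)^d\ud|\kappa|(y).
\end{equation}
We also record how cancellation is used. Write $x=mz$ with $m\in N_i'$ and $z\in N_i$. If $\Psi$ is cancellative, then $\Psi*\Phi_\mu=\iint\Psi(mz)\,m*(z*\Phi_\mu-\Phi_\mu)\ud z\ud m$, and so
\begin{equation}\label{eq:canc}
\|\Psi*\Phi_\mu\|_1\lesssim|||\Phi|||_0\iint|\Psi(mz)|\min(1,|\delta_{-\mu}z|)\ud z\ud m.
\end{equation}

\subsection{Reduction to finitely many kernels}
\begin{lem}\label{lem:upper}
There are finite sets $\cF_\infty\subset\cD$ and $\cF_2\subset\{\Phi*w\colon\Phi\in\cD,\ w\text{ full}\}$ with the following property. Put $\Sigma_q:=\sum_{\Theta\in\cF_q}[\Theta]_q^\sharp$. If $\eps>0$ and $\eta\le\eta_0(\eps)$, then
$$
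[\Psi]_q\lesssim_\eps|||\Psi|||_\eps\,\Sigma_q
$$
for all smooth $\Psi$, assumed cancellative if $q=2$. If such a $\Psi$ is admissible, then also $[\Psi]_q^\sharp\lesssim_\Psi\Sigma_q$.
\end{lem}
\begin{proof}
The last claim follows from the first and \eqref{eq:sob}. Let $|||\Psi|||_\eps=1$. We have
\begin{equation}\label{eq:holder}
\|\Psi*y-\Psi\|_1\lesssim|y|^c,\qquad|y|\le1.
\end{equation}
Indeed, $|\Psi*Y|(x)\lesssim|Y|(1+|x|)^d\sum_j|Y_j*\Psi|(x)$. So the region $|x|\le R$ contributes $O(R^C|y|)$, while its complement contributes $O(R^{-c})$, and we optimize in $R$.

Write each of $\phi$ and $\phi-\phi_{-\one}$ as a finite sum of kernels $K*\sigma$ with $K,\sigma\in\cD$. In the second case we can take $\int K=0$, by first writing the function as a sum of derivatives. Let $\cF_\infty$ be the set of these $\sigma$. Since $\Psi=\Psi*\phi+\sum_{l\ge1}\Psi*(\phi-\phi_{-\one})_{l\one}$ in $L^1$, it suffices to bound
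$$
\sum_{l\ge0}[\Psi^l*\sigma_{l\one}]_q,\qquad\Psi^l:=\Psi*K_{l\one},
$$
where, by \eqref{eq:holder},
$$
\|\Psi^l\|_1\lesssim2^{-cl},\qquad\int(1+|x|)^c|\Psi^l|\lesssim1.
$$
For $q=\infty$, the claim now follows from \eqref{eq:mink} and the Cauchy--Schwarz inequality.

For $q=2$, use Lemma \ref{lem:fact}(a) to write each $\Delta\sigma$ as a finite sum of kernels $K'*\Theta$, and let $\cF_2$ be the set of these $\Theta$. By \eqref{eq:tele}, it suffices to bound
$$
\sum_{l\ge0}\sum_{\mu\le l\one}[\Psi^l*K'_\mu*\Theta_\mu]_2.
$$
We claim that $\|\Psi^l*K'_\mu\|_1\lesssim2^{-c(l+|\mu|)}$. Let $\mu_i$ be the smallest coordinate of $\mu$. If $\mu_i\ge-2dl$, then $|\mu|\lesssim l$, and the bound for $\|\Psi^l\|_1$ suffices. Otherwise $l+|\mu|\lesssim|\mu_i|$, and $\gamma\cdot\mu\le\mu_i+dl\le\mu_i/2$ for all degrees $\gamma$ of $\fh_i$. Thus $|\delta_{-\mu}z|\le2^{\mu_i/2}|z|$ on $N_i$, and the claim follows from \eqref{eq:canc} and the moment bound for $\Psi^l$. Finally,
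$$
\int\log^{2d}(2+|y|)\,|\Psi^l*K'_\mu|(y)\ud y\lesssim(1+|\mu|)^{2d}.
$$
So the series converges by \eqref{eq:mink} and Cauchy--Schwarz, if $\eta$ is small.
\end{proof}

\begin{prop}\label{prop:lower}
If $\psi$ is admissible and $\int\psi=1$, then
$$
\Sigma_\infty\lesssim[\psi]_\infty\qquad\text{and}\qquad\Sigma_2\lesssim[\Delta\psi]_2.
$$
\end{prop}
\begin{proof}
By monotone convergence we may take $\eta>0$, and then $\Sigma_q<\infty$ because $f\in L^1$. By \eqref{eq:sob}, we have $\Sigma_q\lesssim\sup_{\Theta\in\mathcal C}[\Theta]_q$, where $\mathcal C$ is a bounded subset of $\cD$, consisting of cancellative kernels if $q=2$. Let $\Psi:=\psi$ if $q=\infty$, and $\Psi:=\Delta\psi$ if $q=2$. We claim that, for a fixed small $\eps>0$ and every $\theta>0$, there is a finite set $\Lambda\subset\Z^k$ such that
\begin{equation}\label{eq:approx}
\Big|\Big|\Big|\Theta-\sum_{\mu\in\Lambda}\Theta*\Psi_\mu\Big|\Big|\Big|_\eps\le\theta,\qquad\Theta\in\mathcal C.
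\end{equation}

By dominated convergence, $|||\Theta-\Theta*\psi_{L\one}|||_\eps\to0$ as $L\to\infty$, uniformly on $\mathcal C$. This settles $q=\infty$. For $q=2$, fix a large $L$ and take $\Lambda=(-L',L]^k\cap\Z^k$. Then $\sum_{\mu\in\Lambda}\Psi_\mu-\psi_{L\one}$ is a sum of terms $\pm\psi_\nu$, where $\nu\in\{-L',L\}^k$ and some $\nu_i$ equals $-L'$. By \eqref{eq:canc}, $|||\Theta*\psi_\nu|||_0\lesssim2^{dL-L'}$. On the other hand, $|||\Theta*\psi_\nu|||_{\eps_0}\lesssim2^{CL'}$ for some $\eps_0>0$. By H\"older's inequality, $|||\Theta*\psi_\nu|||_\eps\to0$ as $L'\to\infty$, provided that $\eps$ is small, independently of $L$. This proves \eqref{eq:approx}.

Put $G_n:=\pi(\Psi_n)f$. For $\mu\in\Lambda$, the function $|\pi(\Theta_{n-\mu})G_n|$ is dominated by the average of $|G_n|$ over $x\,\delta_nQ$, where $Q$ is a ball depending on $\Lambda$. This average is
$$
\lesssim\big(\sup\nolimits_{x\,\delta_nQ}|G_n|\big)^{1/2}M(|G_n|^{1/2})(x).
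$$
We apply Cauchy--Schwarz, then \eqref{eq:sob} and Lemma \ref{lem:upper} to the first factor, and the $L^2(\ell^{2q})$ bound for $M$ to the second. This gives $[\Theta*\Psi_\mu]_q\lesssim_\Lambda\Sigma_q^{1/2}[\Psi]_q^{1/2}$. Together with \eqref{eq:approx} and Lemma \ref{lem:upper}, we obtain
$$
\Sigma_q\le C\theta\,\Sigma_q+C_\theta\,\Sigma_q^{1/2}[\Psi]_q^{1/2}.
$$
It remains to choose $\theta$ small and absorb.
\end{proof}

Let $\|\cdot\|_{(A)}$ be the Schwartz norm of order $A$. For a fixed large $A$, we define the grand maximal function
$$
\cM f(x):=\sup_{v\in\R^k}\ \sup_{\|\Phi\|_{(A)}\le1}|\pi(\Phi_v)f(x)|.
$$
Up to a constant we may restrict to $v\in\Z^k$. Expand $\Phi$ in Hermite functions $H_b$. The coefficients decay like any prescribed power of $|b|$ if $A$ is large, while $|||H_b|||_1$ grows polynomially. Hence Lemma \ref{lem:upper}, with $\eta=0$, gives
\begin{equation}\label{eq:grand}
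\|\cM f\|_1\lesssim\Sigma_\infty.
\end{equation}

\section{Upper bound for the square function}
Suppose that $\cM f\in L^1$. Fix $t>0$ and put
$$
E:=\{\cM f\le t\},\qquad\mathcal E:=\int_E(\cM f)^2+t^2|E^c|.
$$
We move the cancellation from $f$ to $1_E$, one parameter at a time. The following statement is arranged to be stable under this operation.

\begin{prop}\label{prop:merry}
Let $I_0,\dots,I_{k+1}$ be disjoint, possibly empty, subsets of $[k]$ with union $J$. Let $w^j$ be a word containing $I_j$, let $\Phi^j\in\cS$, and put $\Psi^j:=\Phi^j*w^j$. Then, uniformly in the coordinates of $v$ outside $J$,
\begin{equation}\label{eq:merry}
\int_{\R^J}\int_N|\pi(\Psi^0_v)f|^2\prod_{j=1}^{k+1}|\pi(\Psi^j_v)1_E|^2\ud x\ud v_J\lesssim\mathcal E\prod_{j=0}^{k+1}\|\Phi^j\|_{\cS}^2.
\end{equation}
The constant and the order of the norms depend on the words.
\end{prop}
\begin{proof}
We use induction on $|I_0|$, for all $J$ at once. The Schwartz norms are suppressed when their role is clear.

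\emph{The case $I_0=\emptyset$.} One of the sets $I_1,\dots,I_{k+1}$ is empty, say $I_{k+1}$. Given $x$ and $v$, let $R:=\inf\{|y|\colon x\delta_vy\in E\}$. Since
$$
\pi(\Psi^0_v)f(x)=\pi((y^{-1}*\Psi^0)_v)f(x\delta_vy),
$$
we have $|\pi(\Psi^0_v)f(x)|\lesssim(1+R)^Ct$. Also $|\pi(\Psi^{k+1}_v)1_E(x)|\lesssim(1+R)^{-C}$. Thus the product of these two factors is $\lesssim t$, and all factors involving $1_E$ are bounded.

If $J=\emptyset$, the integrand is $\lesssim(\cM f)^2$ on $E$ and $\lesssim t^2$ on $E^c$, and we are done. Otherwise, let $p\ge1$ be the number of non-empty sets $I_j$. For these $j$ we have $\pi(\Psi^j_v)1_E=-\pi(\Psi^j_v)1_{E^c}$. So the left side of \eqref{eq:merry} is
$$
\lesssim t^2\int_N\prod_{j\colon I_j\ne\emptyset}\Big(\int_{\R^{I_j}}\sup_{v_{[k]\setminus I_j}}|\pi(\Psi^j_v)1_{E^c}|^2\ud v_{I_j}\Big)\ud x\lesssim t^2|E^c|,
$$
by H\"older's inequality and Lemma \ref{lem:LP} with the exponent $2p$.

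\emph{Choice of a parameter.} Let $I_0\ne\emptyset$. Read $w^0$ from right to left, and let $i$ be the last type in $I_0$ to make its first appearance. Then $w^0=w'*X*w$, where $X$ has type $i$, while $w$ contains $I_0\setminus\{i\}$ and has no letter of type $i$. If some $w^j$, $j\ge1$, has a letter of type $i$, we move $i$ from $I_0$ to $I_j$ and apply the induction hypothesis. So we assume that none has.

Let $(X_a)$ be a homogeneous basis of the first layer of $\fh_i$. Let $h^s$ be the heat kernel on $N_i$ of $\mathcal L:=-\sum_aX_a^2$, and put $h:=h^1$. Recall that $h\in\cS(N_i)$ \cite[Ch.~1]{FoS}, and that $h^s=h_{re_i}$ for $s=4^{-r}$.

\emph{Step 1: we may assume that $\Psi^0=X_a*h*\sigma*w$ with $\sigma\in\cS(N_i')$.} The function $\Phi^0*w'*X$ has zero image in $N/N_i$. Expanding it in Hermite functions $\sigma^b$ of the $N_i'$ variable, we write it as $\sum_b\xi^b*\sigma^b$. The functions $\xi^b\in\cS(N_i)$ have integral zero, and their Schwartz norms decay rapidly in $b$. For each such $\xi$, Taylor's formula gives
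$$
\xi=\sum_{j<\ell}\frac1{j!}\,\xi*\mathcal L^j*h+\frac1{(\ell-1)!}\int_0^1s^{\ell-1}\,\xi*\mathcal L^\ell*h^s\ud s.
$$
Each $\xi*\mathcal L^j$, including $j=0$, is a sum of terms $\xi'*X_a$ with $\xi'\in\cS(N_i)$. Therefore $\Psi^0$ is a superposition of the kernels
$$
y*X_a*h^s*\sigma^b*w=s^{-1/2}\,y*(X_a*h*\sigma^b*w)_{re_i},\qquad y\in N_i,\quad s=4^{-r}\le1.
$$
If $\ell$ is large, any prescribed power of $(1+|y|)(1+|b|)/s$ has integral $\lesssim\|\Phi^0\|_{\cS}$ against the coefficients of this superposition. For one such kernel, take $x\delta_vy$ and $v+re_i$ as new variables in \eqref{eq:merry}. This removes $y$ and $r$ from $\Psi^0$, and replaces $\Psi^j$ by $(y^{-1}*\Psi^j)_{-re_i}$ for $j\ge1$. These kernels have the same words as before, and their Schwartz norms have grown by at most a power of $(1+|y|)/s$. Minkowski's inequality completes the reduction.

\emph{Step 2: we may assume that $\Phi^j=h*\sigma^j$ with $\sigma^j\in\cS(N_i')$, for $j\ge1$.} Let $\sigma^j$ be the image of $\Phi^j$ in $N/N_i\cong N_i'$. By \eqref{eq:div}, the kernel $(\Phi^j-h*\sigma^j)*w^j$ is a sum of kernels whose words contain $I_j\cup\{i\}$. Terms with such a factor are covered by the induction hypothesis.

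\emph{Step 3: the heat flow.} Freeze the coordinates of $v$ other than $v_i$, and put $s:=4^{-v_i}$. The kernels $\sigma*w$ and $\sigma^j*w^j$ live on $N_i'$, so their dilates do not depend on $v_i$. Hence all of the functions
$$
u_0:=\pi((h*\sigma*w)_v)f,\qquad u_j:=\pi((h*\sigma^j*w^j)_v)1_E
$$
solve the same equation $\partial_su=\sum_aZ_a^2u$, where the left invariant vector fields $Z_a:=s^{-1/2}\delta_vX_a$ do not depend on $s$. Put $D_{j,a}:=(Z_au_j)\prod_{l\ne j}u_l$. The left invariant derivatives of $u_0$ are in $L^1\cap L^\infty$, and those of the other $u_j$ are bounded. So we may integrate by parts, and get
$$
-\frac{\mathrm d}{\mathrm ds}\int_N\prod_ju_j^2=\sum_a\int_N\Big(2\sum_jD_{j,a}^2+8\sum_{j<l}D_{j,a}D_{l,a}\Big)\ge\sum_a\int_N\Big(D_{0,a}^2-C\sum_{j\ge1}D_{j,a}^2\Big).
$$
Consequently, for every $s_0>0$,
\begin{equation}\label{eq:energy}
\sum_a\int_{s_0}^\infty\int_ND_{0,a}^2\ud x\ud s\le\int_N\prod_ju_j^2\Big|_{s=s_0}+C\sum_a\sum_{j\ge1}\int_0^\infty\int_ND_{j,a}^2\ud x\ud s.
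\end{equation}
Integrate this in $v_{J\setminus\{i\}}$. Notice that $|\mathrm ds|=(\log4)\,s\ud v_i$, and that $s^{1/2}Z_a$ acts on $u_j$ by placing $X_a$ in front of its kernel. Thus, as $s_0\to0$, the left side dominates the expression that we want to bound.

The first term on the right is an instance of \eqref{eq:merry} with $i$ removed from $I_0$ and from $J$. In the remaining terms $f$ has the kernel $h*\sigma*w$, and one factor has the kernel $(X_a*h*\sigma^j)*w^j$. By \eqref{eq:div}, the latter is a sum of kernels whose words contain $I_j\cup\{i\}$. So the induction hypothesis bounds the whole right side by $C\mathcal E$, uniformly in $s_0$.
\end{proof}

\begin{cor}\label{cor:S<M}
We have $\Sigma_2\lesssim\|\cM f\|_1$.
\end{cor}
\begin{proof}
Let $\Psi=\Phi*w$ with $w$ full. Apply Proposition \ref{prop:merry} with $I_0=[k]$, $\Psi^0=\Psi$, and all the other kernels equal to a fixed smooth probability density supported in $B$. The factors involving $1_E$ are at least $1/2$ on the set $\{M1_{E^c}\le c\}$, whose complement has measure $\lesssim|E^c|$. By \eqref{eq:dist},
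$$
\Big\|\Big(\int_{\R^k}|\pi(\Psi_v)f|^2\ud v\Big)^{1/2}\Big\|_1\lesssim\|\Phi\|_{\cS}\|\cM f\|_1.
$$
If $\Theta=\Phi*w\in\cF_2$, the kernels appearing in \eqref{eq:sob} for $\Theta$ have the form $\Phi'*w$, with $\Phi'$ in a bounded subset of $\cD$. Hence $[\Theta]_2^\sharp\lesssim\|\cM f\|_1$.
\end{proof}

\section{Upper bound for the maximal function}
\subsection{Decay in $L^2$}
Fix a smooth, symmetric, compactly supported probability density $\beta^i$ on $N^{\{i\}}$, and put $P^i_l:=\pi(\beta^i_{le_i})$, $l\in\Z$. These operators are self-adjoint contractions on $L^2$. Their maximal operator $M^i:=\sup_lP^i_l|\cdot|$ is bounded on $L^2$, by the Hardy--Littlewood theorem on $N^{\{i\}}$. For $n\in\Z^k$ put
$$
R^i_{l,n}:=1_{\{l\ge n_i\}}-P^i_l.
$$
For $\rho\ge1$, a \emph{$\rho$-kernel} is a cancellative $K\in\cD$ supported in $\{|x|\le\rho\}$, with $|||K|||_0\le\rho$.

\begin{lem}\label{lem:mautner}
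If $K$ is a $\rho$-kernel, then $\|R^i_{l,0}\,\pi(K)\|_{L^2\to L^2}\lesssim\rho^C2^{-c|l|}$.
\end{lem}
\begin{proof}
Let $\|g\|_2=1$ and $\xi:=\rho^{-1}\pi(K)g$. Then $\|\xi\|_2\le1$ and $\|\pi(y)\xi-\xi\|_2\lesssim|y|$. This settles the case $l\ge0$.

Let $\alpha$ be the law of $mxx'm^{-1}$, where $m,x,x'$ are independent, $x$ and $x'$ have the law $\beta^i$, and $m$ has a smooth compactly supported density on $N_i'$. We claim that, for some integer $r$,
\begin{equation}\label{eq:smooth}
\|\alpha^{*r}*z-\alpha^{*r}\|\lesssim|z|^c,\qquad z\in N_i,
\end{equation}
in total variation. The measure $\alpha^{*r}$ is the image of a test function $\varphi$ under a polynomial map into $N_i$. The conjugates $mN^{\{i\}}m^{-1}$ generate $N_i$, since their Lie algebras generate $\fh_i$. So, for some $r$, the range of this map has positive measure. By Sard's theorem, one of its maximal Jacobian minors $\mathcal J$ is a non-zero polynomial.

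Split $\varphi$ smoothly into parts supported in $\{|\mathcal J|\le2\theta\}$ and $\{|\mathcal J|\ge\theta\}$. The first part has mass $O(\theta^c)$. On the support of the second, a left invariant field $Y$ on $N_i$ lifts to a field whose coefficients are polynomials divided by $\mathcal J$. Integrating by parts, we see that the $Y$-derivative of the image of the second part has total variation $O(|Y|\theta^{-2})$. For $|z|\le1$, the choice $\theta=|z|^{1/3}$ gives \eqref{eq:smooth}, which is trivial for $|z|>1$.

Now let $l<0$ and $P:=P^i_l$. Define $\mu\in\R^k$ by $\mu_i=l$ and $\mu_j=|l|/(2d)$ for $j\ne i$. Then
$$
|\delta_\mu m|\le2^{-|l|/(2d)}|m|\quad(m\in N_i'),\qquad|\delta_{-\mu}z|\le2^{-|l|/2}|z|\quad(z\in N_i).
$$
The operator $\mathcal A:=\pi(\alpha_\mu)$ is the average of $\pi(\delta_\mu m)P^2\pi(\delta_\mu m)^{-1}$, so it is positive. The first inequality above and the spectral theorem give
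$$
\|P\xi\|_2^2\lesssim\langle\mathcal A\xi,\xi\rangle+2^{-c|l|}\le\|\mathcal A^r\xi\|_2^{1/r}+2^{-c|l|}.
$$
By the cancellation of $K$, the second inequality and \eqref{eq:smooth},
$$
\|\mathcal A^r\xi\|_2\le\iint|K(zm)|\,\|\alpha_\mu^{*r}*z-\alpha_\mu^{*r}\|\ud z\ud m\lesssim\rho^C2^{-c|l|}.\qedhere
$$
\end{proof}

It follows that, for a fixed cancellative $K\in\cD$ and $r\le k+1$,
\begin{equation}\label{eq:prod}
\|R^{i_1}_{l_1,n}\cdots R^{i_r}_{l_r,n}\,\pi(K_n)\|_{L^2\to L^2}\lesssim2^{-c\max_j|l_j-n_{i_j}|}.
\end{equation}
Indeed, by dilation we may take $n=0$, and we use induction on $r$. Put $L:=\max_{j\ge2}|l_j|$. The product without its first factor has norm $\lesssim2^{-cL}$, and it equals $\pi(K')$ for a $C2^{CL}$-kernel $K'$. By Lemma \ref{lem:mautner}, the whole product has norm $\lesssim\min(2^{-cL},2^{CL-c|l_1|})$. A geometric mean gives \eqref{eq:prod}.

\subsection{Truncated sums}
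\begin{prop}\label{prop:trunc}
Let $K\in\cD$ be cancellative, and let $(g_n)_{n\in\Z^k}$ be a finitely supported family in $L^2$. Then
$$
\Big\|\sup_{\lambda\in\Z^k}\Big|\sum_{n\le\lambda}\pi(K_n)g_n\Big|\Big\|_2^2\lesssim\sum_n\|g_n\|_2^2.
$$
\end{prop}
\begin{proof}
For $J\subset[k]$ and $\lambda\in\Z^J$ define
$$
U_J(\lambda):=\sum_{n\colon n_J\le\lambda}\pi(K_n)g_n,\qquad\zeta_n^\lambda:=\Big(\prod_{j\in J}R^j_{\lambda_j,n}\Big)\pi(K_n)g_n.
$$
All products of operators are taken in increasing order of the index. We bound $U_J^*:=\sup_\lambda|U_J(\lambda)|$ by induction on $|J|$. Expanding the product gives
$$
\sum_n\zeta_n^\lambda=\sum_{I\subset J}(-1)^{|I|}\Big(\prod_{i\in I}P^i_{\lambda_i}\Big)U_{J\setminus I}(\lambda_{J\setminus I}),
$$
and therefore
$$
U_J^*\le\Big(\sum_\lambda\Big|\sum_n\zeta_n^\lambda\Big|^2\Big)^{1/2}+\sum_{\emptyset\ne I\subset J}\Big(\prod_{i\in I}M^i\Big)U^*_{J\setminus I}.
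$$
It remains to estimate the first term, also when $J=\emptyset$.

Let $n\ne n'$ and $n_J=n'_J$. Choose $j$ so that $|n_j-n_j'|$ is maximal, say with $n_j>n_j'$, and put $l:=\lfloor(n_j+n_j')/2\rfloor$. Since $P^j_l$ is self-adjoint,
$$
\langle\zeta_n^\lambda,\zeta_{n'}^\lambda\rangle=-\langle R^j_{l,n}\zeta_n^\lambda,\zeta_{n'}^\lambda\rangle+\langle\zeta_n^\lambda,R^j_{l,n'}\zeta_{n'}^\lambda\rangle.
$$
By \eqref{eq:prod},
$$
|\langle\zeta_n^\lambda,\zeta_{n'}^\lambda\rangle|\lesssim2^{-c|\lambda-n_J|-c|n-n'|}\|g_n\|_2\|g_{n'}\|_2,
$$
and this also holds for $n=n'$. Summing first with $n_J$ fixed, we get
$$
\Big\|\sum_n\zeta_n^\lambda\Big\|_2\lesssim\sum_{\nu\in\Z^J}2^{-c|\lambda-\nu|}\Big(\sum_{n\colon n_J=\nu}\|g_n\|_2^2\Big)^{1/2}.
$$
Young's inequality on $\Z^J$ finishes the proof.
\end{proof}

\begin{cor}\label{cor:M<S}
We have $\Sigma_\infty\lesssim\Sigma_2$.
\end{cor}
\begin{proof}
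By Proposition \ref{prop:lower}, it suffices to bound $[\phi]_\infty$ for the kernel $\phi$ of Lemma \ref{lem:fact}(b). By \eqref{eq:tele}, it is then enough to bound the $L^1$ norm of
$$
G:=\sup_\lambda\Big|\sum_{n\le\lambda}\pi(K_n)G_n\Big|,\qquad G_n:=\pi(\Theta_n)f,
$$
for cancellative $K,\Theta\in\cD$. The series converge absolutely. Put $F:=\|(G_n^*)\|_{\ell^2}$, so that $\|F\|_1\lesssim\Sigma_2$ by Lemma \ref{lem:upper}.

Let $\Omega:=\{F>t\}$, and let $g_n(z):=G_n(z)$ if $(z,n)$ is good for $\Omega$, and $g_n(z):=0$ otherwise. By \eqref{eq:tent}, $\sum_n\|g_n\|_2^2\le2\int_{\Omega^c}F^2$. By \eqref{eq:good}, we have $\pi(K_n)G_n=\pi(K_n)g_n$ for all $n$ on the set $\{M1_\Omega\le c\}$. The complement of this set has measure $\lesssim|\Omega|$. Proposition \ref{prop:trunc} and Fatou's lemma now give \eqref{eq:dist}, and so $\|G\|_1\lesssim\|F\|_1$.
\end{proof}

\section{Characterizations of the Hardy space}
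\subsection{Multi-stratified groups}
We can now collect the estimates.
\begin{thm}\label{thm:main}
Let $N$ be $k$-stratified, and let $\psi$ be admissible with $\int\psi=1$. For $f\in L^1(N)$ put $u(x,v):=\pi(\psi_v)f(x)$, and define $u^*$ and $Su$ by \eqref{eq:uS}. Then
$$
\|u^*\|_1\sim\|Su\|_1\sim\Big\|\sup_{n\in\Z^k}|\pi(\psi_n)f|\Big\|_1\sim\Big\|\Big(\sum_{n\in\Z^k}|\pi((\Delta\psi)_n)f|^2\Big)^{1/2}\Big\|_1\sim\|\cM f\|_1,
$$
with infinite values allowed. The constants depend only on $N$ and $\psi$. In particular, the space $H^1$ of those $f$ for which these norms are finite does not depend on $\psi$.
\end{thm}
\begin{proof}
By \eqref{eq:grand} and Corollaries \ref{cor:S<M} and \ref{cor:M<S}, we have $\Sigma_\infty\sim\Sigma_2\sim\|\cM f\|_1$. By Proposition \ref{prop:lower} and Lemma \ref{lem:upper},
$$
\Sigma_\infty\lesssim[\psi]_\infty\le\|u^*\|_1\le[\psi]_\infty^\sharp\lesssim\Sigma_\infty,
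$$
and also
$$
\Sigma_2\lesssim[\Delta\psi]_2,\qquad\|Su\|_1\le[\partial_1\cdots\partial_k\psi]_2^\sharp\lesssim\Sigma_2.
$$
It remains to prove $[\Delta\psi]_2\lesssim\|Su\|_1$. Let $U:=\partial_{v_1}\cdots\partial_{v_k}u$. Then $\pi((\Delta\psi)_n)f(x)$ is the integral of $U(x,\cdot)$ over $n-[0,1]^k$. So it suffices to bound $G(x):=\|U(x,\cdot)\|_{L^2(\R^k)}$ in $L^1$. With $\Omega:=\{Su>t\}$,
$$
\int_{\Omega^c}(Su)^2=\iint|U(y,v)|^2\,\frac{|yB_v\setminus\Omega|}{|B_v|}\ud y\ud v\ge\frac12\int_{\{M1_\Omega\le1/2\}}G^2.
$$
This gives \eqref{eq:dist} with $F=Su$.
\end{proof}

\begin{rem}
The space $H^1$ is non-trivial. Choose a letter $X_i$ of each type $i$. The enveloping algebra $\mathcal U$ of $\fn$ is an Ore domain, so there is a non-zero $W\in\bigcap_iX_i\,\mathcal U$. Let $f=\pi(W)g$ with $g\in\cD$. If $\Theta=\Phi*w$, where $\Phi\in\cD$ and $w$ is a full word of degree $\gamma$, then
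$$
\|\pi(\Theta_n)f\|_1\lesssim\min(2^{n_1},\dots,2^{n_k},2^{-\gamma\cdot n})\lesssim2^{-c|n|}.
$$
By Lemma \ref{lem:fact}(a), we conclude that $f\in H^1$.
\end{rem}

\begin{rem}\label{rem:SIO}
Let $K,\Theta\in\cD$ be cancellative. The proof of Corollary \ref{cor:M<S} also shows that the singular integrals $\sum_n\eps_n\pi((K*\Theta)_n)$ map $H^1$ into $L^1$, uniformly over finitely supported sequences with $|\eps_n|\le1$.
\end{rem}

\subsection{Symmetric spaces}
Let $G$ be a connected semisimple Lie group with finite centre, with Iwasawa decomposition $G=KAN^+$ and simple restricted roots $\alpha_1,\dots,\alpha_k$, $k\ge1$. Let $N$ be the nilpotent group opposite to $N^+$. Its Lie algebra is graded by $\fn_\gamma:=\mathfrak g_{-\sum\gamma_i\alpha_i}$ and is generated by the spaces $\mathfrak g_{-\alpha_i}$. Thus $N$ is $k$-stratified, and $\delta_v$ is conjugation by the element $a_v\in A$ with $\alpha_i(\log a_v)=v_i\log2$.

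The map $(x,v)\mapsto xa_vK$ identifies $N\times\R^k$ with $G/K$, and $|B_v|^{-1}\ud x\ud v$ is a multiple of the Riemannian volume. The Poisson integral of $f\in L^1(N)$ is the harmonic function
\begin{equation}\label{eq:poisson}
u(x,v)=\pi(\psi_v)f(x),\qquad\psi(x)=c\,e^{-2\varrho(H(x))},\qquad\int\psi=1.
\end{equation}
Here $\varrho$ is the half-sum of the positive roots with multiplicities, and $H(x)$ is defined by $x\in Ke^{H(x)}N^+$. We use the classical fact that $e^{-(1+\theta)\varrho(H(x))}$ is integrable on $N$ for every $\theta>0$; see \cite[Ch.~IV, \S6]{He}.

\begin{thm}\label{thm:sym}
Let $G/K$ be a Riemannian symmetric space of non-compact type and of any rank. If $u$ is the Poisson integral of $f\in L^1(N)$, then
$$
\|u^*\|_{L^1(N)}\sim\|Su\|_{L^1(N)}\sim\|\cM f\|_{L^1(N)}.
$$
\end{thm}
\begin{proof}
By Theorem \ref{thm:main}, we only need to check that the kernel \eqref{eq:poisson} is admissible. For each fixed $x$, the function $(y,v)\mapsto(y*\psi_v)(x)$ is positive and harmonic on $G/K$. Harnack's inequality and interior estimates give
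$$
\psi(yx)\sim\psi(x)\quad(y\in B),\qquad|w*\partial^a\psi|\lesssim_{w,a}\psi.
$$
Since $\psi$ is integrable, the first relation shows that $\psi(x)\to0$ as $x\to\infty$.

Next, $e^{2\varrho(H(x))}=\|\Ad(x)\omega\|$, where $\omega$ is a unit vector in the top exterior power of the Lie algebra of $N^+$, and the norm is $K$-invariant. So $\psi^{-2}$ is a polynomial that tends to infinity. By the Tarski--Seidenberg theorem, such a polynomial grows at least like a power \cite[Appendix A.2]{Ho}. Thus $\psi(x)\lesssim(1+|x|)^{-c}$. For small $\eps>0$ we get $\int(1+|x|)^\eps\psi\lesssim\int\psi^{3/4}<\infty$, as required.
\end{proof}

\section{Counterexamples in the Euclidean Zygmund setting}\label{sec:euclid}
We now work on $\R^3$. Put $\Phi_{s,t}(x):=(st)^{-2}\Phi(x_1/s,x_2/t,x_3/(st))$ and, for a fixed large $A$,
$$
\cM_Zf:=\sup_{s,t>0}\ \sup_{\|\Phi\|_{(A)}\le1}|\Phi_{s,t}*f|.
$$
Let $\chi_1\in C^\infty(\R)$ and $\chi_2\in C^\infty(\R^2)$ be supported in $\{1/2\le|\xi|\le2\}$, with $\sum_p|\chi_i(2^{-p}\xi)|^2=1$ for $\xi\ne0$. The Zygmund square function (cf.\ \cite{FP,HLLTW}) is
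$$
S_Zf:=\Big(\sum_{p,r\in\Z}\big|\chi_1(2^{-p}D_1)\,\chi_2(2^{-r}D_2,2^{-p-r}D_3)f\big|^2\Big)^{1/2}.
$$
Let $T$ be the operator with symbol $\xi_3(\xi_1^2\xi_2^2+\xi_3^2)^{-1/2}$. It is shown in \cite{LM} that this is a Fefferman--Pipher multiplier.

\begin{thm}\label{thm:euclid}
\textup{(a)} For all large integers $m$ there is a Schwartz function $f$ with
$$
\|\cM_Zf\|_1\lesssim m^2,\qquad\|S_Zf\|_1\gtrsim m^3,\qquad\|Tf\|_1\gtrsim m^3.
$$

\textup{(b)} There is a Schwartz function $f$ with $S_Zf\in L^1$ and $\cM_Zf\notin L^1$.
\end{thm}
\begin{proof}
Fix $\varphi\in\cS(\R)$ with $1_{[-1/2,1/2]}\le\widehat\varphi\le1_{[-1,1]}$, and write $\varphi_t(x):=t^{-1}\varphi(x/t)$.

(a) Let $n:=m^4$ and $P:=8^{n+1}$. We take $f(x):=F(x_1,x_2)\,a(x_3)$, where
$$
F:=\sum_{j=1}^nF_j,\qquad F_j:=\varphi(x_1)\varphi(x_2)e^{i(8^jx_1+8^{n+1-j}x_2)},\qquad a:=\varphi_{2^{-2m}/P}-\varphi_{2^{-m}/P}.
$$
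By lacunarity $\|F\|_2\sim\|F\|_4\sim\sqrt n$, and so $\|F\|_1\gtrsim m^2$. We can write $a=\sum_{l=m+1}^{2m}a_l$, where the $a_l$ are $L^1$-normalized dilates of one Schwartz function and have frequencies $|\xi_3|\sim2^lP$. Hence the classical grand maximal function $a^*$ satisfies $\|a^*\|_1\lesssim m$. The Hilbert transform satisfies $|Ha(x)|\gtrsim1/|x|$ for $C2^{-2m}\le P|x|\le c2^{-m}$, so $\|Ha\|_1\gtrsim m$.

\emph{Lower bounds.} The spectrum of $F_j\otimes a_l$ lies in the box
$$
|\xi_1|\sim8^j,\qquad|\xi_2|\sim8^{n+1-j},\qquad|\xi_3|\sim2^lP,
$$
on which $|\xi_1\xi_2|\sim2^{-l}|\xi_3|$. Rescale this box to unit size. Then the symbol of $T$ differs from $\sgn\xi_3$ by $O(2^{-l})$, together with its derivatives. Summing over $j$ and $l$ gives
$$
\|Tf\|_1\ge\|F\|_1\|Ha\|_1-Cn2^{-m}\gtrsim m^3.
$$
Similarly, only $O(1)$ pairs $(p,r)$ meet each box, and for these pairs $|2^{-r}\xi_2|\sim2^{-l}$. So replacing $\chi_2(2^{-r}D_2,\cdot)$ by $\chi_2(0,\cdot)$ changes $\|S_Zf\|_1$ by $O(n2^{-m})$. After this replacement, the square function is the product of a one-parameter square function of $F$ in $x_1$ and one of $a$ in $x_3$. By the classical $H^1$ theory \cite{FS}, its $L^1$ norm is $\gtrsim\|F\|_1\|Ha\|_1\gtrsim m^3$.

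\emph{Upper bound.} Decompose $\widehat\Phi$ dyadically and rescale each piece by a Zygmund dilation. Since $A$ is large, this reduces us to $\Phi$ with $\widehat\Phi$ supported in $[-1,1]^3$, and with a bounded Schwartz norm of some fixed high order. Then $\Phi_{s,t}*(F_j\otimes a)$ vanishes unless
\begin{equation}\label{eq:range}
Pt/2\le8^j\le2/s\qquad\text{and}\qquad s,t\le1.
\end{equation}
Put $\omega(x_1,x_2):=(1+x_1^2+x_2^2)^{-2}$.

If $st\ge2^{-2m}/P$, only $O(m)$ indices $j$ satisfy \eqref{eq:range}. Integrating first in the third variable, we see that each of them contributes $\lesssim\omega(x_1,x_2)a^*(x_3)$. So the supremum over these scales has $L^1$ norm $\lesssim m^2$.

If $st<2^{-2m}/P$, the third scale is finer than both scales in $a$. Taking absolute values, we get
$$
|\Phi_{s,t}*f(x)|\lesssim\omega(x_1,x_2)\,M_{\mathrm{str}}(F/\omega)(x_1,x_2)\,\widetilde a(x_3),
$$
where $M_{\mathrm{str}}$ is the strong maximal operator, and $\widetilde a$ is a sum of two $L^1$-normalized bumps independent of $s,t$. The functions $F_j/\omega$ have disjoint spectra, because $1/\omega$ is a polynomial. Hence the right side has $L^1$ norm $\lesssim\|F/\omega\|_2\lesssim\sqrt n=m^2$.

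(b) Let $f:=b\otimes\varphi\otimes b$, where $b\ne0$ and $\widehat b\in C_c^\infty((1,2))$. Only finitely many terms of $S_Zf$ are non-zero, so $S_Zf\in L^1$. For $\Phi=\varphi\otimes\varphi\otimes\varphi$, $t\ge2$ and $st=1/4$, we have $\Phi_{s,t}*f=b\otimes\varphi_t\otimes b$. Therefore $\cM_Zf(x)\gtrsim|b(x_1)b(x_3)|/|x_2|$ for large $|x_2|$, and this is not integrable.
\end{proof}

\end{document}
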